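\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\EHI}{\mathrm{EHI}}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$ }\vcenter{\hbox{$#2#3$ }}\kern-.6\wd0}}
\def\dashint{\Xint-}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

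\begin{document}

\title{The exponents of the elliptic Harnack inequality for $p$-energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the scale-invariant elliptic Harnack inequality for $p$-harmonic functions can depend on $p$. For complete Riemannian metrics on $\R^n$ that are volume doubling and linearly locally contractible, the sets of exponents for which it holds are exactly the $F_\sigma$ subsets of $(1,\infty)$ when $n\ge3$, and exactly the $F_\sigma$ subsets invariant under $p\mapsto p/(p-1)$ when $n=2$. Every $F_\sigma$ set is also realized by a smooth doubling weight on Euclidean space for which two-sided capacity bounds and the Faber--Krahn and cutoff Sobolev inequalities hold for all $p$.
\end{abstract}

\section{Introduction}

For a fixed exponent $p$, the elliptic Harnack inequality $\EHI_p$ is closely tied to Poincar\'e and cutoff Sobolev inequalities. On a volume doubling space, the basic relation is
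\begin{equation}\label{eq_equiv}
\EHI_p+\text{cap}(\Psi)\ \Leftrightarrow\ \text{PI}(\Psi)+\text{CS}(\Psi).
\end{equation}
For $p=2$ this is part of the theory of heat kernel estimates \cite{GHL15}, and it underlies the stability theorem of Barlow and Murugan \cite{BM18}. For general $p$, it was proved under structural assumptions by Yang \cite{Yan25,Yan26a}, in part by a technique of Elenius and Kinnunen \cite{EK26}.

A space usually carries a whole family of $p$-energies, and one wants to know what the Harnack inequality for one exponent says about the others. In the classical regime $\Psi(r)=r^p$, it says a great deal. Volume doubling and a $(1,p)$-Poincar\'e inequality imply $\EHI_p$; see \cite{CHS01}. By H\"older's inequality and the theorem of Keith and Zhong \cite{KZ08}, they then imply $\EHI_q$ for all $q>p-\varepsilon$. Accordingly, the exponents for which the parabolic Harnack inequality holds, if there are any, form an open half-line \cite{EK26}. Outside this regime we know of no such result. Theorems comparing different exponents, such as those of \cite{Yan26b}, assume the functional inequalities for every $p$ in an interval. Whether regularity for the Laplacian gives regularity for the $p$-Laplacian is asked informally in \cite[Section 5]{GYZ23}.

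This paper describes all the possibilities. The set of exponents for which $\EHI_p$ holds is always an $F_\sigma$ set, that is, a countable union of closed sets. In dimension $n\ge3$ there is no other restriction, even for conformally flat metrics with bounded geometry and almost Euclidean volume growth. On doubling, linearly locally contractible planes there is exactly one other restriction, namely
$$\EHI_p\ \Leftrightarrow\ \EHI_{p/(p-1)}.$$

The proof of this duality uses conjugate functions \cite{AL88}, in the spirit of the classical duality of capacities and moduli \cite{Zie67}. Its main step bounds the oscillation of a $p$-harmonic function by its energy under $\EHI_p$. For this we adapt the harmonic replacement argument of \cite{EK26,Yan26a}, together with capacity comparisons whose linear versions are in \cite{BM18}. For $p=2$, a related link between planar geometry and Harnack inequalities is due to Murugan \cite{Mur19}.

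Our examples are products of one-dimensional media with infinitely many periodic scales, of the kind studied by Owhadi \cite{Owh03}. For $p=2$, it is known that a product whose factors have different scale functions can fail the Harnack inequality \cite{HS01,Bar04}. We show that for our products this is the only obstruction, and that the mismatch between the factors can be prescribed almost freely as a function of $p$. The dimension enters through the map $p\mapsto(n-1)p/(p-1)$, which is an involution only for $n=2$.

The precise statements require some notation. Exponents lie in $(1,\infty)$, and $p'=p/(p-1)$. We write $\lesssim$, $\gtrsim$ and $\asymp$ for inequalities up to positive constants, which may depend on $p$. A \emph{weighted manifold} is a complete, connected, non-compact smooth Riemannian manifold $(M,g)$ with a measure $m$ of smooth positive density. If no measure is specified, $m$ is the Riemannian volume. For an open ball $B=B(x,r)$, put $\delta B=B(x,\delta r)$ and $V(x,r)=m(B)$. Averages are written $\dashint_B f$ or $f_B$.

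A function $u\in W^{1,p}_{\mathrm{loc}}(U)$ is \emph{$p$-superharmonic} in $U$ if
$$\int|\nabla u|^{p-2}\langle\nabla u,\nabla\varphi\rangle\dd m\ge0\quad\text{for all }0\le\varphi\in C_c^\infty(U),$$
and \emph{$p$-harmonic} if both $u$ and $-u$ are $p$-superharmonic. We use the following classical facts \cite{HKM06,Tol84}. The comparison principle and the strong minimum principle hold, and $p$-harmonic functions are $C^1$. For bounded open $U$ and $f\in W^{1,p}(U)$, there is a unique $p$-harmonic function in $f+W_0^{1,p}(U)$. It is the unique minimizer of the $p$-energy in this class, and is called the \emph{$p$-harmonic replacement} of $f$.

The elliptic Harnack inequality $\EHI_p$ asks for constants $C_H,A_H>1$ such that
\begin{equation*}\tag*{$\EHI_p$}
\sup_Bu\le C_H\inf_Bu
\end{equation*}
for every ball $B$ and every non-negative $p$-harmonic function $u$ in $A_HB$. By chaining along geodesics, we may always take $A_H=2$. The \emph{Harnack set} of $M$ is
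$$\mathcal H(M)=\{p\in(1,\infty):\EHI_p\text{ holds on }M\}.$$

Volume doubling, VD, means that $V(x,2r)\lesssim V(x,r)$ for all $x,r$. Linear local contractibility, LC, means that for some $\Lambda\ge1$ every ball $B$ is contractible inside $\Lambda B$. Bounded geometry means bounded sectional curvature and positive injectivity radius. For open sets $E\Subset\Omega\Subset M$ and a ball $B$, put
$$\capa_p(E,\Omega)=\inf\left\{\int|\nabla f|^p\dd m:f\in W^{1,p}_0(\Omega),\ f\ge1\text{ a.e. on }E\right\},\qquad\capa_p(B)=\capa_p(B,2B).$$

Fix an arbitrary non-decreasing function $h:[0,\infty)\to[1,\infty)$ with $h(r)\to\infty$ as $r\to\infty$. Our main theorem is the following classification.

\begin{theorem}\label{thm_main}
Let $n\ge2$ and $S\subseteq(1,\infty)$. The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $S=\mathcal H(\R^n,g)$ for some complete Riemannian metric $g$ satisfying VD and LC.
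\item $S$ is an $F_\sigma$ set and, if $n=2$, it is invariant under $p\mapsto p'$.
\end{enumerate}
Moreover, $g$ can be chosen conformal to the Euclidean metric, with bounded geometry, and with
\begin{equation}\label{eq_vol}
r^n\lesssim V(x,r)\lesssim h(r)r^n\quad\text{for all }x\in\R^n,\ r>0.
\end{equation}
\end{theorem}

The restriction in dimension two comes from the next result.

\begin{theorem}\label{thm_dual}
Let $g$ be a complete Riemannian metric on $\R^2$ satisfying VD and LC. For any $p$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\EHI_p$.
\item $\sup_B\,\capa_p(B)^{1/p}\,\capa_{p'}(2B)^{1/p'}<\infty$, where $B$ ranges over all balls.
\item $\EHI_{p'}$.
\end{enumerate}
\end{theorem}

The same freedom is present under all the assumptions used for (\ref{eq_equiv}). A \emph{scale function} is a homeomorphism $\Psi$ of $[0,\infty)$ with $(R/r)^{\beta_*}\lesssim\Psi(R)/\Psi(r)\lesssim(R/r)^{\beta^*}$ for $r\le R$, where $0<\beta_*\le\beta^*$. Each of the following conditions is required for some $A>1$ and all balls $B=B(x,r)$:
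\begin{align*}
&\capa_p(B,AB)\asymp V(x,r)/\Psi(r),\tag*{cap($\Psi$)}\\
&\int_B|f|^p\dd m\lesssim\Psi(r)\int_B|\nabla f|^p\dd m,\quad f\in W_0^{1,p}(B),\tag*{FK($\Psi$)}\\
&\int_B|f-f_B|^p\dd m\lesssim\Psi(r)\int_{AB}|\nabla f|^p\dd m,\quad f\in W^{1,p}(AB),\tag*{PI($\Psi$)}\\
&\int_{AB}|f|^p|\nabla\eta_B|^p\dd m\lesssim\int_{AB}\Big(|\nabla f|^p+\frac{|f|^p}{\Psi(r)}\Big)\dd m,\quad f\in W^{1,p}(AB).\tag*{CS($\Psi$)}
\end{align*}
In the last line, $\eta_B$ is some Lipschitz function with values in $[0,1]$, compactly supported in $AB$ and equal to $1$ near $\overline B$.

\begin{theorem}\label{thm_weight}
The Harnack set of any weighted manifold is an $F_\sigma$ set. Conversely, let $n\ge2$ and let $S\subseteq(1,\infty)$ be an $F_\sigma$ set. There is a smooth weight $w$ on $\R^n$, with $1\le w(x)\le h(|x|)$, such that Euclidean space with the measure $w\dd x$ satisfies VD and has the following property. For every $p$, there is a scale function $\Psi_p$ for which $\mathrm{cap}(\Psi_p)$, $\mathrm{FK}(\Psi_p)$ and $\mathrm{CS}(\Psi_p)$ hold, and
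$$\EHI_p\ \Leftrightarrow\ \mathrm{PI}(\Psi_p)\ \Leftrightarrow\ p\in S.$$
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\arabic*)]
\item The condition $h\to\infty$ is sharp. If $V(x,r)\asymp r^n$ and LC holds, then Semmes' theorem \cite{Sem96} gives a $(1,1)$-Poincar\'e inequality, and hence $\mathcal H(\R^n,g)=(1,\infty)$. A weight bounded above and below also gives $\EHI_p$ for all $p$.
\item The spaces of Theorem \ref{thm_weight} satisfy, for every $p$, all hypotheses of \cite[Theorem 1.1]{Yan26a} other than $\EHI_p$. Indeed, the metric is Euclidean, $\mathrm{FK}(\Psi_p)$ gives positivity of the bottom of the spectrum, and $p$-superharmonic functions have lower semi-continuous versions \cite{HKM06}. If $2\in S$, then sub-Gaussian heat kernel estimates with scale function $\Psi_2$ hold by \cite{GHL15}. Taking $S=\{2\}$, we see that such estimates imply $\EHI_p$ for no $p\ne2$.
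\end{enumerate}
\end{remark}

The sets $\{2\}$, $(1,\infty)\setminus\{2\}$ and $\mathbb Q\cap(1,\infty)$ are $F_\sigma$ and invariant under $p\mapsto p'$. By Baire's theorem, $(1,\infty)\setminus\mathbb Q$ is not $F_\sigma$. This gives the following consequence.

\begin{corollary}
For each $n\ge2$, there are complete metrics of bounded geometry on $\R^n$ for which $\EHI_p$ holds, respectively, exactly for $p=2$, exactly for $p\ne2$, and exactly for rational $p$. On no weighted manifold does it hold exactly for irrational $p$.
\end{corollary}

\section{Proof of Theorem \ref{thm_dual}}

In both this section and the next we use the following Caccioppoli inequality. Let $u>0$ be $p$-harmonic, let $\gamma\ne p-1$, and let $\eta\ge0$ be a bounded $W^{1,p}$ function with compact support in the domain of $u$. Testing with $\eta^pu^{\gamma-p+1}$ and applying H\"older's inequality gives
\begin{equation}\label{eq_Cacc}
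\int\eta^pu^{\gamma-p}|\nabla u|^p\dd m\le\left(\frac{p}{|\gamma-p+1|}\right)^p\int u^\gamma|\nabla\eta|^p\dd m.
\end{equation}

The minimizer $u$ in $\capa_p(E,\Omega)$, extended by zero, is called the \emph{$p$-potential} of $(E,\Omega)$. It takes values in $[0,1]$ and equals $1$ on $E$. Comparison with $u+t\varphi$ and $(u-t\varphi)_+$, for $t,\varphi\ge0$, shows that $u$ is $p$-superharmonic in $\Omega$ and that $1-u$ is $p$-superharmonic in $M\setminus\overline E$.

For the rest of this section, $M=(\R^2,g)$ satisfies VD and LC, and $q=p'$. By LC, a loop in a ball $B$ has winding number zero around every point outside $\Lambda B$. By VD, the endpoints of a path in a ball of radius $R$ are joined by a chain of at most $C(R/\rho)$ points of the path, with consecutive distances less than $\rho$. This is what we mean below by chaining along a path.

\begin{lemma}\label{lem_Jordan}
Let $B=B(x,r)$ and $\delta\in(0,1]$. Let $v\in C_c^\infty(2B)$ equal $1$ on $\delta B$, and let $t\in(0,1)$ be a regular value of $v$. Then $\{v=t\}$ contains a Jordan curve whose interior $D$ satisfies $\delta B\subseteq D\subseteq2\Lambda B$.

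Consequently, any two points of $\overline{B(x,R)}\setminus2\Lambda B$ are joined by a path in $\overline{B(x,R)}\setminus B$.
\end{lemma}

\begin{proof}
The oriented boundary of $\{v>t\}$ consists of finitely many Jordan curves and has winding number $1$ around $x$. One of these curves therefore surrounds $x$, and with it the connected set $\delta B$. Its interior lies in $2\Lambda B$ by LC. For the last assertion, take $\delta=1$. From each of the two points follow a minimizing geodesic towards $x$ until it first meets the curve, and then move along the curve.
\end{proof}

The proof has two steps. The first is the easier one. It uses the classical method of integrating $|\nabla\log u|$ over separating curves; compare \cite{Gra80}.

\begin{proposition}\label{prop_suff}
Condition (b) of Theorem \ref{thm_dual} implies $\EHI_q$.
\end{proposition}

\begin{proof}
After adding a small constant, it suffices to consider a positive $q$-harmonic function $u$ in $5\Lambda B$. Apply (\ref{eq_Cacc}) with exponent $q$, with $\gamma=0$, and with the $q$-potential of $(2B,4B)$ as $\eta$. This gives $\int_{2B}|\nabla\log u|^q\dd m\lesssim\capa_q(2B)$.

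By smoothing the $p$-potential of $(B,2B)$, choose $v\in C_c^\infty(2B)$ with $v=1$ on $\frac12B$ and $\int|\nabla v|^p\dd m\le2\capa_p(B)$. By Lemma \ref{lem_Jordan} and the maximum principle, for almost every $t\in(0,1)$,
$$\osc_{\frac12B}\log u\le\int_{\{v=t\}}|\nabla\log u|\dd s.$$
Integrating in $t$, and using the coarea formula and H\"older's inequality, we get
\[\osc_{\frac12B}\log u\le\int_{2B}|\nabla\log u||\nabla v|\dd m\lesssim\capa_q(2B)^{1/q}\capa_p(B)^{1/p}\lesssim1.\qedhere\]
\end{proof}

In the second step we derive (b) from $\EHI_p$. Three lemmas are needed.

\begin{lemma}\label{lem_pos}
Assume $\EHI_p$. There is $c>0$ such that, if $u\ge0$ is $p$-superharmonic in $4B$ and $u\ge1$ a.e. on $B$, then $u\ge c$ a.e. on $2B$.
\end{lemma}

\begin{proof}
Let $v$ be the $p$-potential of $(\frac1{4\Lambda}B,3B)$ and put $a=\max_{\partial B}v$. The strong minimum principle gives $a>0$, and the maximum principle gives $v\le a$ outside $B$. By comparison, $u\ge v/a$ a.e. on $3B\setminus B$. By Lemma \ref{lem_Jordan}, any two points of $\overline{2B}\setminus B$ are joined by a path in $\overline{2B}\setminus\frac1{2\Lambda}B$. Chaining $\EHI_p$ along such paths gives $v\ge ca$ on $2B\setminus B$.
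\end{proof}

\begin{lemma}\label{lem_cap}
Assume $\EHI_p$, and let $A\ge2$. If $B=B(x,r)$ and $B'=B(y,r')$ satisfy $d(x,y)\le Ar$ and $r/A\le r'\le Ar$, then
$$\capa_p(B')\le C_A\,\capa_p(B,AB)\le C_A\,\capa_p(B).$$
\end{lemma}

\begin{proof}
Constants in this proof may depend on $A$. By iterating Lemma \ref{lem_pos}, the $p$-potential of $(B,12AB)$ is bounded below on $3AB$. Hence
\begin{equation}\label{eq_inner}
\capa_p(3AB,12AB)\lesssim\capa_p(B,12AB).
\end{equation}

Next we claim that, for any ball $B_0=B(z,\rho)$ and any $A'\ge6\Lambda$,
\begin{equation}\label{eq_outer}
\capa_p(B_0,6\Lambda B_0)\le C_{A'}\,\capa_p(B_0,A'B_0).
\end{equation}
Let $u$ be the $p$-potential of $(B_0,A'B_0)$. Then $1-u$ is $p$-superharmonic outside $\overline{B_0}$ and equals $1$ outside $A'B_0$. By Lemma \ref{lem_Jordan}, a point at distance $(A'+1)\rho$ from $z$ is joined to any point of $6\Lambda B_0\setminus4\Lambda B_0$ by a path in $\overline{(A'+1)B_0}\setminus2B_0$. Chain Lemma \ref{lem_pos} along this path, using balls of radius $\rho/4$. We obtain $1-u\ge c$ a.e. on $6\Lambda B_0\setminus4\Lambda B_0$, with $c=c(A')>0$. Thus $c^{-1}(u-1+c)_+\mathbf 1_{5\Lambda B_0}$ is admissible for $(B_0,6\Lambda B_0)$, which proves (\ref{eq_outer}).

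Now cover $B'$ by boundedly many balls $B_i$ of radius $r'/(6\Lambda)$ centered in $B'$. They lie in $3AB$, and $12AB\subseteq A'B_i$ for some $A'=A'(A,\Lambda)$. By subadditivity, (\ref{eq_outer}) and (\ref{eq_inner}),
\[\capa_p(B')\le\sum_i\capa_p(B_i,6\Lambda B_i)\lesssim\sum_i\capa_p(B_i,12AB)\lesssim\capa_p(B,12AB)\le\capa_p(B,AB).\qedhere\]
\end{proof}

\begin{lemma}\label{lem_osc}
Assume $\EHI_p$. If $\psi$ is bounded and $p$-harmonic in $B=B(x,r)$, then
$$\Big(\osc_{\frac18B}\psi\Big)^p\capa_p(B)\lesssim\int_B|\nabla\psi|^p\dd m.$$
\end{lemma}

\begin{proof}
Write $\mathcal E=\int_B|\nabla\psi|^p\dd m$, and let $\mathcal B$ be the family of balls $B'=B(y,\rho)$ with $d(x,y)+8\rho\le r$. We first show that, for any $\varepsilon>0$ and $B'\in\mathcal B$,
\begin{equation}\label{eq_step}
\osc_{B'}\psi\le\varepsilon\osc_{4B'}\psi+C_\varepsilon\big(\mathcal E/\capa_p(B')\big)^{1/p}.
\end{equation}
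Put $a=\osc_{B'}\psi$. We may assume $a>\varepsilon\osc_{4B'}\psi$. Let $y_0$ and $y_1$ be a minimum and a maximum point of $\psi$ on $\overline{B'}$. By the standard oscillation decay that follows from $\EHI_p$, there is $\delta=\delta(\varepsilon)\in(0,1)$ such that $\psi$ oscillates by at most $a/4$ on each $B_i=B(y_i,\delta\rho)$. The function
$$f=\min\Big\{1,\tfrac2a\big(\psi-\psi(y_0)-\tfrac a4\big)_+\Big\}$$
is then $0$ on $B_0$ and $1$ on $B_1$. Let $v\ge0$ be its $p$-harmonic replacement in $4B'$. By $\EHI_p$, either $v\le1/2$ throughout $2B'$, or $v\ge1/(2C_H)$ throughout $2B'$. In both cases $|f-v|\ge1/(2C_H)$ on one of the two balls $B_i$. For this ball, Lemma \ref{lem_cap} and the minimality of $v$ give
$$\capa_p(B')\le C_\varepsilon\,\capa_p(B_i,4B')\le C_\varepsilon'\int_{4B'}|\nabla(f-v)|^p\dd m\le C_\varepsilon''a^{-p}\mathcal E.$$
This proves (\ref{eq_step}).

We remove the first term by Simon's absorption argument \cite{Sim97}. Iterating Lemma \ref{lem_cap} gives $b>0$ such that $\capa_p(B)\lesssim(r/\rho)^{pb}\capa_p(B')$ for all $B'=B(y,\rho)\in\mathcal B$. Let
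$$\Xi=\sup_{B(y,\rho)\in\mathcal B}(\rho/r)^b\osc_{B(y,\rho)}\psi<\infty.$$
If $B'=B(y,\rho)\in\mathcal B$, then $B(z,\rho/2)\in\mathcal B$ for every $z\in4B'$. Dividing geodesics from $y$ into eight equal parts, we obtain $(\rho/r)^b\osc_{4B'}\psi\le2^{b+4}\Xi$. So (\ref{eq_step}) with $\varepsilon=2^{-b-5}$ yields $\Xi\le\frac12\Xi+C(\mathcal E/\capa_p(B))^{1/p}$. Since $\frac18B\in\mathcal B$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop_nec}
$\EHI_p$ implies condition (b) of Theorem \ref{thm_dual}.
\end{proposition}

\begin{proof}
Let $B=B(x,r)$, $A=100\Lambda^2$ and $K=\capa_q(B,AB)$. We claim that
\begin{equation}\label{eq_K}
K^{1/q}\capa_p(B)^{1/p}\lesssim1.
\end{equation}
Let $u$ be the $q$-potential of $(B,AB)$. On $U=AB\setminus\overline B$, the $1$-form $\omega=*(|\nabla u|^{q-2}\mathrm du)$ is continuous and weakly closed, so it has local $C^1$ primitives $\psi$. Since $(p-1)(q-1)=1$, we have $|\nabla\psi|^{p-2}\mathrm d\psi=*\mathrm du$. Thus $\psi$ is $p$-harmonic and $|\nabla\psi|^p=|\nabla u|^q$.

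We first compute the periods of $\omega$. Two cycles in a planar open set are homologous if they have the same winding number around each point of its complement. Hence there is $P\in\R$ such that $\int_\Gamma\omega=kP$ for each cycle $\Gamma$ in $U$ with winding number $k$ on $\overline B$ and $0$ outside $AB$. Take $\zeta\in C_c^\infty(AB)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\overline B$. Its regular level sets are such cycles with $k=1$, so the coarea formula gives
$$|P|=\Big|\int|\nabla u|^{q-2}\langle\nabla u,\nabla\zeta\rangle\dd m\Big|=K.$$
The last equality holds because $u+t(\zeta-u)$ is admissible for all $t\in\R$.

Next we find a short loop around $B$. By Lemma \ref{lem_Jordan}, there is a Jordan curve $J\subseteq52\Lambda B\setminus26\Lambda B$ surrounding $x$. Let $Y$ be a maximal $r$-separated subset of $J$. By VD, $\#Y\lesssim1$. Make $Y$ a graph by joining each pair of points at distance less than $3r$ by a fixed minimizing geodesic.

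Divide $J$ into arcs of diameter less than $r$, with successive endpoints $z_j$, and choose $y_j\in Y$ with $d(y_j,z_j)<r$. The arc from $z_j$ to $z_{j+1}$ and the geodesics $z_{j+1}y_{j+1}$, $y_{j+1}y_j$, $y_jz_j$ form a loop in $B(y_j,3r)$. By LC, this loop does not wind around $x$. So the closed walk $(y_j)$ has non-zero winding number around $x$. Splitting the walk at repeated vertices, we obtain a closed walk $\Gamma$ with the same property and with at most $\#Y$ edges. Since $\Gamma\subseteq55\Lambda B\setminus\overline B$, it winds around no point outside $AB$. Therefore $|\int_\Gamma\omega|\ge K$.

For $y\in Y$, put $B_y=B(y,24r)$. Then $\Lambda B_y\Subset U$, so by LC the form $\omega$ has a bounded primitive $\psi_y$ on $B_y$. For an edge $e$ issuing from $y$, Lemmas \ref{lem_osc} and \ref{lem_cap} give
$$\Big|\int_e\omega\Big|\le\osc_{\frac18B_y}\psi_y\lesssim\big(K/\capa_p(B_y)\big)^{1/p}\lesssim\big(K/\capa_p(B)\big)^{1/p}.$$
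Summing over the edges of $\Gamma$ proves (\ref{eq_K}).

Finally, cover $2B$ by boundedly many balls $B_i$ of radius $r/A$ centered in $2B$. By (\ref{eq_K}) for $B_i$ and Lemma \ref{lem_cap},
\[\capa_q(2B)\le\sum_i\capa_q(B_i,AB_i)\lesssim\sum_i\capa_p(B_i)^{-q/p}\lesssim\capa_p(B)^{-q/p}.\qedhere\]
\end{proof}

Propositions \ref{prop_nec} and \ref{prop_suff} give (a)$\Rightarrow$(b)$\Rightarrow$(c). Exchanging $p$ and $p'$ gives (c)$\Rightarrow$(a), and Theorem \ref{thm_dual} is proved.

\section{Proofs of Theorems \ref{thm_main} and \ref{thm_weight}}

There are four steps. The first gives the general restriction on Harnack sets.

\begin{proposition}\label{prop_Fsigma}
For any weighted manifold $M$, the set $\mathcal H(M)$ is $F_\sigma$.
\end{proposition}

\begin{proof}
Let $H_j$ be the set of $p$ for which $\EHI_p$ holds with $C_H=j$ and $A_H=2$. Since $\mathcal H(M)=\bigcup_{j\ge2}H_j$, it suffices to show that the closure of $H_j$ in $(1,\infty)$ lies in $\mathcal H(M)$.

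Let $p_k\in H_j$ tend to $p\in(1,\infty)$, and let $u\ge0$ be $p$-harmonic in $3B$. Choose a smooth domain $D$ with $2B\subseteq D\Subset3B$. Then $u\in C^1(\overline D)$. Let $u_k\ge0$ be the $p_k$-harmonic replacement of $u$ in $D$. For $1<s<p$ and large $k$,
$$\Big(\dashint_D|\nabla u_k|^s\Big)^{1/s}\le\Big(\dashint_D|\nabla u_k|^{p_k}\Big)^{1/p_k}\le\Big(\dashint_D|\nabla u|^{p_k}\Big)^{1/p_k}\longrightarrow\Big(\dashint_D|\nabla u|^p\Big)^{1/p}.$$
A subsequence of $u_k$ therefore converges a.e., and weakly in each $W^{1,s}(D)$ with $s<p$, to some $v\in u+W_0^{1,s}(D)$. Letting $s\uparrow p$ gives $\|\nabla v\|_{L^p(D)}\le\|\nabla u\|_{L^p(D)}$. As $D$ is smooth and $v-u$ has zero trace, $v-u\in W^{1,p}_0(D)$. By uniqueness of the minimizer, $v=u$. Passing to the limit in $u_k(y)\le ju_k(z)$ for $y,z\in B$, we obtain $\sup_Bu\le j\inf_Bu$. Hence $p\in\mathcal H(M)$.
\end{proof}

In the second step, we decide when the Harnack inequality holds in a box for a product weight. Fix $p$ and $n\ge2$. Let $w_1,\dots,w_n$ be Borel weights on $\R$, locally bounded above and away from zero. Assume that the measures
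$$\mathrm d\mu_i=w_i\dd t,\qquad\mathrm d\sigma_i=w_i^{-1/(p-1)}\dd t$$
are doubling. Let $w$ be a smooth weight with $w(x)\asymp\prod_iw_i(x_i)$. In this step, gradients are Euclidean, while averages and $p$-harmonic functions refer to $\mathrm d\mu=w\dd x$.

For a box $Q=I_1\times\dots\times I_n$, let $tQ$ be its concentric dilate, and put
$$\Psi^i(Q)=\mu_i(I_i)\sigma_i(I_i)^{p-1},\quad\Psi^-(Q)=\min_i\Psi^i(Q),\quad\Psi^+(Q)=\max_i\Psi^i(Q),\quad\Theta(Q)=\frac{\Psi^+(Q)}{\Psi^-(Q)}.$$
By doubling, a dilation by a bounded factor changes these quantities and $\mu(Q)$ by bounded factors. No constant below depends on the position or the shape of $Q$.

\begin{lemma}\label{lem_box}
Let $\chi=n/(n-1)$. There is $\beta>0$ such that the following hold for every box $Q$.
\begin{enumerate}[label=(\alph*)]
\item $\int_Q|f|^p\dd\mu\lesssim\Psi^-(Q)\int_Q|\nabla f|^p\dd\mu$ for $f\in W_0^{1,p}(Q)$.
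\item $\int_Q|f-f_Q|^p\dd\mu\lesssim\Psi^+(Q)\int_Q|\nabla f|^p\dd\mu$ for $f\in W^{1,p}(Q)$.
\item $(\dashint_Q|f|^{p\chi})^{1/\chi}\lesssim\dashint_Q|f|^p+\Psi^+(Q)\dashint_Q|\nabla f|^p$ for $f\in W^{1,p}(Q)$.
\item For $1\le s<t\le3$, there is a Lipschitz function $0\le\eta\le1$, equal to $1$ on $sQ$ and to $0$ outside $tQ$, such that for all $\varepsilon\in(0,1)$ and $f\in W^{1,p}(tQ)$,
$$\int_{tQ}|f|^p|\nabla\eta|^p\dd\mu\le\varepsilon\int_{tQ}|\nabla f|^p\dd\mu+\frac{C}{\varepsilon^\beta(t-s)^\beta\Psi^-(Q)}\int_{tQ}|f|^p\dd\mu.$$
\item There is a Lipschitz function $f:\R^n\to[0,1]$ such that $Q\cap\{f=0\}$ and $Q\cap\{f=1\}$ have measure comparable to $\mu(Q)$, and $\int_{AQ}|\nabla f|^p\dd\mu\le C_A\,\mu(Q)/\Psi^+(Q)$ for all $A\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $\mu$ by $\mu_1\otimes\dots\otimes\mu_n$, and in (a)--(d) we may take $f$ smooth. On an interval $I$, H\"older's inequality gives
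\begin{equation}\label{eq_1d}
\Big(\osc_If\Big)^p\le\sigma_i(I)^{p-1}\int_I|f'|^p\dd\mu_i,
\end{equation}
and consequently
\begin{equation}\label{eq_1dsup}
\sup_I|f|^p\lesssim\frac1{\mu_i(I)}\int_I|f|^p\dd\mu_i+\sigma_i(I)^{p-1}\int_I|f'|^p\dd\mu_i.
\end{equation}

(a) Apply (\ref{eq_1d}) in a direction realizing $\Psi^-(Q)$, and integrate.

(b) Let $P_i$ be the average over $x_i\in I_i$. It is a contraction of $L^p(Q;\mu)$, and (\ref{eq_1d}) gives $\|f-P_if\|_p^p\le\Psi^i(Q)\|\partial_if\|_p^p$. Now use $f-f_Q=\sum_iP_1\cdots P_{i-1}(f-P_if)$.

(c) Let $F_i=\sup_{x_i\in I_i}|f|^p$. Then $|f|^{p\chi}\le\prod_iF_i^{1/(n-1)}$, and $F_i$ does not depend on $x_i$. The Loomis--Whitney inequality gives $\dashint_Q|f|^{p\chi}\le\prod_i(\dashint_QF_i)^{1/(n-1)}$. Estimate each factor by (\ref{eq_1dsup}).

(d) Take $\eta(x)=\prod_i\eta_i(x_i)$, where $\eta_i$ is $1$ on $sI_i$ and $0$ outside $tI_i$, and $|\eta_i'|=w_i^{-1/(p-1)}/\sigma_i(J)$ on each component $J$ of $tI_i\setminus sI_i$. On $J$ we have $|\eta_i'|^p\dd\mu_i=\sigma_i(J)^{-p}\dd\sigma_i$. Divide $J$ into $L$ intervals $J_k$ of equal length. By (\ref{eq_1dsup}),
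$$\int_{J_k}|f|^p|\eta_i'|^p\dd\mu_i\lesssim\Big(\frac{\sigma_i(J_k)}{\sigma_i(J)}\Big)^p\int_{J_k}|\partial_if|^p\dd\mu_i+\frac{1}{\mu_i(J_k)\sigma_i(J)^{p-1}}\int_{J_k}|f|^p\dd\mu_i.$$
Doubling measures on $\R$ are also reverse doubling. Hence, for some $\beta_1,\beta_2>0$,
$$\sigma_i(J_k)/\sigma_i(J)\lesssim L^{-\beta_1},\qquad\mu_i(J_k)\sigma_i(J)^{p-1}\gtrsim((t-s)/L)^{\beta_2}\Psi^i(Q).$$
Take $L=\lceil C\varepsilon^{-1/(p\beta_1)}\rceil$ with $C$ large. Integrate in the other variables and sum over $k$, $J$ and $i$.

(e) Let $i$ realize $\Psi^+(Q)$, and let $J$ be the middle third of $I_i$. Take $f(x)=\sigma_i(J\cap(-\infty,x_i))/\sigma_i(J)$. Its energy on $AQ$ is $\sigma_i(J)^{1-p}\prod_{j\ne i}\mu_j(AI_j)$, and the assertions follow from doubling.
\end{proof}

We recall an elementary iteration lemma \cite[Lemma 6.1]{Giu03}. Let $\Phi\ge0$ be bounded on $[s_0,t_0]$ and satisfy $\Phi(s)\le\vartheta\Phi(t)+K(t-s)^{-b}$ for $s_0\le s<t\le t_0$, where $0\le\vartheta<1$ and $b>0$. Then $\Phi(s_0)\le C(\vartheta,b)K(t_0-s_0)^{-b}$.

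\begin{proposition}\label{prop_box}
\begin{enumerate}[label=(\arabic*)]
\item If $\Theta(Q)\le\Theta_0$, then $\sup_Qu\le C(\Theta_0)\inf_Qu$ for all non-negative $p$-harmonic $u$ in $4Q$.
\item Let $A,H\ge1$. If $\sup_Qu\le H\inf_Qu$ for all non-negative $p$-harmonic $u$ in $AQ$, then $\Theta(Q)\le C_AH^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We use Moser iteration, with constants depending on $\Theta_0$. We may assume $u>0$, so that $u$ and $1/u$ are $C^1$ on $\overline{3Q}$. Let
$$\mathcal G=\{\pm(p-1)\chi^{j+1/2}:j\in\Z\}.$$
Then $\chi\mathcal G=\mathcal G$, and $|\gamma/(\gamma-p+1)|$ is bounded on $\mathcal G$. Let $\gamma\in\mathcal G$ and $f=u^{\gamma/p}$. By (\ref{eq_Cacc}) and Lemma \ref{lem_box}(d), with a small $\varepsilon$ independent of $\gamma$,
$$\int_{sQ}|\nabla f|^p\dd\mu\le\frac12\int_{tQ}|\nabla f|^p\dd\mu+\frac{C}{(t-s)^\beta\Psi^-(Q)}\int_{tQ}f^p\dd\mu,\qquad1\le s<t\le3.$$
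The iteration lemma removes the first term on the right. Lemma \ref{lem_box}(c) on $sQ$ then gives $(\dashint_{sQ}u^{\gamma\chi})^{1/\chi}\lesssim(t-s)^{-\beta}\dashint_{tQ}u^\gamma$. Iterate this along the exponents $\gamma\chi^j$ and the dilation factors $s+2^{-j}(t-s)$. Since $\sum_{j\ge0}\chi^{-j}=n$, we obtain
\begin{equation}\label{eq_MV}
\sup_{sQ}u^\gamma\le C(t-s)^{-n\beta}\dashint_{tQ}u^\gamma,\qquad\gamma\in\mathcal G,
\end{equation}
with $C$ independent of $\gamma$.

By (\ref{eq_Cacc}) with $\gamma=0$ and Lemma \ref{lem_box}(d) with $f=1$, we have $\dashint_{2Q}|\nabla\log u|^p\lesssim1/\Psi^-(Q)$. Normalize $u$ so that $(\log u)_{2Q}=0$. Then Lemma \ref{lem_box}(b) gives $\dashint_{2Q}|\log u|\lesssim1$.

We finish with the argument of Bombieri and Giusti \cite{BG72}. Let $v$ be $u$ or $1/u$, and put $\Phi(s)=\sup_{sQ}(\log v)_+$. Let $1\le s<t\le2$, and suppose $F=\Phi(t)\ge e$. Choose $\gamma\in\mathcal G$ with $\chi^{-1}\log F\le\gamma F\le\log F$. Splitting $tQ$ according to whether $\log v>F/2$, we get
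$$\dashint_{tQ}v^\gamma\le e^{\gamma F/2}+Ce^{\gamma F}/F\lesssim e^{\gamma F/2}.$$
By (\ref{eq_MV}),
$$\Phi(s)\le\frac F2+\frac{\chi F}{\log F}\log\big(C(t-s)^{-n\beta}\big).$$
So either $\Phi(s)\le\frac34F$, or $F\le(C(t-s)^{-n\beta})^{4\chi}$. In all cases, including $F<e$, it follows that $\Phi(s)\le\frac34\Phi(t)+C(t-s)^{-4\chi n\beta}$. The iteration lemma gives $\Phi(1)\lesssim1$. Thus both $u$ and $1/u$ are bounded on $Q$ by a constant.

(2) Let $f$ be as in Lemma \ref{lem_box}(e), and let $u\ge0$ be its $p$-harmonic replacement in $AQ$. By Lemma \ref{lem_box}(a) and the minimality of $u$,
$$\int_{AQ}|u-f|^p\dd\mu\lesssim\Psi^-(AQ)\int_{AQ}|\nabla f|^p\dd\mu\le C_A\,\mu(Q)/\Theta(Q).$$
Hence $\inf_Qu\le C_A\Theta(Q)^{-1/p}$ and $\sup_Qu\ge1-C_A\Theta(Q)^{-1/p}$. The hypothesis now gives $1\le C_A(1+H)\Theta(Q)^{-1/p}$.
\end{proof}

In the third step, we choose the parameters of the construction. Both theorems are treated together, with $\theta=0$ for the weight of Theorem \ref{thm_weight} and $\theta=1$ for the metric of Theorem \ref{thm_main}. We call $\theta=1$, $n=2$ the \emph{planar case}. Put
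$$\alpha(p)=\begin{cases}1,&\theta=0,\\ n-p,&\theta=1,\end{cases}\qquad\alpha^*(p)=-\frac{\alpha(p)}{p-1},\qquad Z(a,s)=1-a+a2^s,$$
and, for $0\le a\le\frac12$,
$$\phi_a(p)=\log Z(a,\alpha(p))+(p-1)\log Z(a,\alpha^*(p))-p\log Z(a,\theta).$$
As we shall see, $\phi_a(p)$ is the contribution of one scale to $\log\Psi^i$.

\begin{lemma}\label{lem_dense}
Let $G$ be continuous on $(1,\infty)$. In the planar case, assume $G(p')=G(p)$. For any compact interval $I\subseteq(1,\infty)$, the function $p\mapsto pG(p)$ lies in the closed linear span in $C(I)$ of the functions $\partial_a\phi_a$, $a\in\mathbb Q\cap(0,\frac12)$.
\end{lemma}

\begin{proof}
Let $\nu$ be a finite signed measure on $I$ annihilating all these functions. By the Hahn--Banach theorem, it suffices to prove $\int pG(p)\dd\nu=0$. Since $\phi_0=0$, we have $\int\phi_a\dd\nu=0$ for all $a\in[0,\frac12]$. Using $\#$ for push-forward, this says that
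$$\int\log\big(1+a(2^s-1)\big)\dd\pi(s)=0,\qquad\pi=\alpha_\#\nu+\alpha^*_\#\big((p-1)\nu\big)-\Big(\int p\dd\nu\Big)\delta_\theta.$$
The measure $\pi$ has compact support and total mass zero. Expanding in powers of $a$ shows that it annihilates all polynomials in $2^s$. Hence $\pi=0$.

If $\theta=0$, then $\alpha^*$ is injective with negative values, while the other two terms of $\pi$ are supported on $\{0,1\}$. So $\nu=0$.

Let $\theta=1$, and put $T(p)=n-\alpha^*(p)=(n-1)p'$. This is a homeomorphism of $(1,\infty)$ onto $W=(n-1,\infty)$. Push $\pi$ forward by $s\mapsto n-s$ and restrict to $W$. The result is
\begin{equation}\label{eq_nu}
\nu|_W=-T_\#\big((p-1)\nu\big).
\end{equation}
If $n=2$, then $W=(1,\infty)$, and (\ref{eq_nu}) gives
$$\int pG(p)\dd\nu=-\int p'G(p')(p-1)\dd\nu=-\int pG(p)\dd\nu,$$
so this integral vanishes.

If $n\ge3$, take total variations in (\ref{eq_nu}). We get $|\nu|(T(E))=\int_E(p-1)\dd|\nu|$ for all Borel sets $E\subseteq(1,\infty)$. With $E=W$, this gives $\int_W(p-1)\dd|\nu|\le|\nu|(W)$. Since $p-1>1$ on $W$, we must have $|\nu|(W)=0$. Taking $E=(1,\infty)$ now gives $\nu=0$.
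\end{proof}

\begin{proposition}\label{prop_seq}
Let $S\subseteq(1,\infty)$ be $F_\sigma$, and invariant under $p\mapsto p'$ in the planar case. There are $a_k,b_k\in\mathbb Q\cap(0,\frac12)$, $k\ge1$, such that the sums
$$\Delta_k(p)=\sum_{j=1}^k\big(\phi_{a_j}(p)-\phi_{b_j}(p)\big)$$
are bounded in $k$ if and only if $p\in S$.
\end{proposition}

\begin{proof}
Write $S$ as an increasing union of compact sets $K_i$, invariant under $p\mapsto p'$ in the planar case. Use the distance $|1/p-1/q|$ on $(1,\infty)$, for which $p\mapsto p'$ is an isometry, and let $\mathrm{dist}(p,\emptyset)=\infty$. Enumerate the functions
$$p\mapsto i\min\{1,\,l\,\mathrm{dist}(p,K_i)\},\qquad i,l=1,2,\dots,$$
as $G_1,G_2,\dots$. If $p\in K_i$, then $\sup_jG_j(p)\le i$. If $p\notin S$, then $\sup_jG_j(p)=\infty$. Let $I_j$ be compact intervals increasing to $(1,\infty)$.

Fix $j$. By Lemma \ref{lem_dense}, there is a combination $P=\sum_{l=1}^Lc_l\,\partial_a\phi_a|_{a=\xi_l}$, with $L\ge1$ and rational $c_l$ and $\xi_l\in(0,\frac12)$, such that $|P(p)-pG_j(p)|\le\frac12$ on $I_j$. For a large integer $J$, form a word of pairs $(a,b)$ by repeating $J$ times the list
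$$(\xi_1+c_1/J,\ \xi_1),\ \dots,\ (\xi_L+c_L/J,\ \xi_L).$$
By Taylor's formula, uniformly on $I_j$, each pair contributes $O(J^{-1})$ to $\sum(\phi_a-\phi_b)$, and each copy of the list contributes $P/J+O(J^{-2})$. So, for large $J$, all partial sums have absolute value at most $pG_j(p)+1$ on $I_j$, and the full sum is at least $pG_j(p)-1$ there.

Append the same word in reverse order, with the two entries of each pair exchanged. The partial sums retrace their values, and the total over the resulting block is identically zero on $(1,\infty)$. Concatenate these blocks over $j$. Each $p$ lies in all but finitely many $I_j$. Hence $\sup_k|\Delta_k(p)|<\infty$ if and only if $\sup_jG_j(p)<\infty$.
\end{proof}

In the fourth step, we construct the spaces. Take $a_k,b_k$ from Proposition \ref{prop_seq}, and put $a_{1,k}=a_k$ and $a_{i,k}=b_k$ for $2\le i\le n$. Choose integers $R_k\ge4^n$ and define
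$$L_{i,k}=\frac{R_k}{Z(a_{i,k},\theta)},\qquad\ell_{i,k}=\prod_{j=1}^kL_{i,j},\qquad\lambda_k=\prod_{j=1}^kR_j,\qquad\ell_{i,0}=\lambda_0=1.$$
Note that $Z(a_{i,k},\theta)$ is a rational number in $[1,\frac32]$. We may therefore take $R_k$ so divisible that $L_{i,k}/4$ and $a_{i,k}L_{i,k}$ are integers, and so large that
\begin{equation}\label{eq_h}
h(\lambda_k/4-1)\ge2^{n^2k},\qquad k\ge1.
\end{equation}

The intervals $[z\ell_{i,k},(z+1)\ell_{i,k})$, $z\in\Z$, are called \emph{$k$-cells}, and so are their products over $i$. For $k\ge1$, the periodic set
$$E_{i,k}=\bigcup_{z\in\Z}\big[(z+\tfrac14)\ell_{i,k},\ (z+\tfrac14+a_{i,k})\ell_{i,k}\big)$$
is a union of $(k-1)$-cells, has density $a_{i,k}$, and misses $(-\ell_{i,k}/4,\ell_{i,k}/4)$. So the sums
$$N_i=\sum_{j\ge1}\mathbf 1_{E_{i,j}},\qquad N(x)=\sum_{i=1}^nN_i(x_i)$$
are locally finite. The superscripts ${\le}k$ and ${>}k$ restrict these sums to $j\le k$ and $j>k$.

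\begin{lemma}\label{lem_cascade}
Let $k\ge0$. Let $I$ be an interval with $|I|\le3\ell_{i,k+1}$, and with $|I|\ge\ell_{i,k}$ if $k\ge1$. Then $\osc_IN_i^{>k}\le4$. For $s\in\R$ and $t_0\in I$,
$$\int_I2^{sN_i}\dd t\asymp|I|\,2^{sN_i^{>k}(t_0)}\prod_{j=1}^kZ(a_{i,j},s),$$
with constants depending only on $s$. In particular, $2^{sN_i}\dd t$ is doubling for every $s\in\R$.
\end{lemma}

\begin{proof}
The function $\mathbf 1_{E_{i,j}}$ jumps only on $\ell_{i,j-1}\Z\setminus\ell_{i,j}\Z$, and these sets are disjoint for different $j$. Thus $N_i^{>k+1}$ is constant on $(k+1)$-cells and changes by at most $1$ between adjacent ones. Since $I$ meets at most four such cells, $\osc_IN_i^{>k}\le3+1$.

As $\mathbf 1_{E_{i,j}}$ is constant on $(j-1)$-cells, induction shows that $2^{sN_i^{\le k}}$ is $\ell_{i,k}$-periodic with mean $\prod_{j\le k}Z(a_{i,j},s)$. This gives the estimate of the integral. For doubling, apply the estimate to $I$ and $2I$, with the least $k\ge0$ such that $|I|<\ell_{i,k+1}$.
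\end{proof}

Let $\widetilde N$ be the convolution of $N$ with a smooth probability density supported in the unit ball. By Lemma \ref{lem_cascade} with $k=0$, we have $|\widetilde N-N|\le4n$ everywhere, and each derivative of $\widetilde N$ of positive order is bounded. Also $\widetilde N\ge0$. With $g_0$ the Euclidean metric, define
$$M=(\R^n,\,g_0,\,2^{\widetilde N}\dd x)\ \text{ if }\theta=0,\qquad M=(\R^n,\,4^{\widetilde N}g_0)\ \text{ if }\theta=1.$$
In both cases the $p$-energy on $M$ is $\int|\nabla f|^p\,2^{\alpha(p)\widetilde N}\dd x$, with the Euclidean gradient. By Lemma \ref{lem_cascade}, the second step applies with $w_i=2^{\alpha(p)N_i}$.

For $r\ge1$, let $k(r)$ be the largest $k$ with $\lambda_k\le r$, and let $k(r)=0$ for $r<1$. Put
$$\tau_i(r)=r\,\frac{\ell_{i,k(r)}}{\lambda_{k(r)}}=r\prod_{j\le k(r)}Z(a_{i,j},\theta)^{-1},\qquad Q(x,r)=\prod_{i=1}^n\big(x_i-\tau_i(r),\,x_i+\tau_i(r)\big).$$
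With $k=k(r)$, we have $\tau_i(r)\le\frac32\ell_{i,k+1}$, and $\tau_i(r)\ge\ell_{i,k}$ if $k\ge1$. So Lemma \ref{lem_cascade} applies to the sides of $Q(x,r)$. Since $\alpha+(p-1)\alpha^*=0$, the factors involving $N_i^{>k}$ cancel in $\Psi^i$, and we obtain
\begin{equation}\label{eq_Psi}
\Psi^i(Q(x,r))\asymp r^p\exp\sum_{j\le k(r)}\phi_{a_{i,j}}(p).
\end{equation}
Thus $\Theta(Q(x,r))\asymp\exp|\Delta_{k(r)}(p)|$, and Proposition \ref{prop_seq} gives
\begin{equation}\label{eq_key}
\sup_{x,r}\Theta(Q(x,r))<\infty\quad\Leftrightarrow\quad p\in S.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_weight}]
The first assertion is Proposition \ref{prop_Fsigma}. For the converse, take $\theta=0$ and $w=2^{\widetilde N}$. Then $Q(x,r)$ is a cube of side $2r$, and VD follows from Lemma \ref{lem_cascade}. If $k=k(4|x|+4)$, then $\widetilde N(x)\le nk$. So $1\le w(x)\le h(|x|)$ by (\ref{eq_h}). By Proposition \ref{prop_box} and (\ref{eq_key}), $\mathcal H(M)=S$.

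In this case $0\le\phi_a(p)\le\log2$, the lower bound being H\"older's inequality. Therefore $P_k=\min_i\exp\sum_{j\le k}\phi_{a_{i,j}}(p)$ satisfies $P_k\le P_{k+1}\le2P_k$. Let $P(r)$ equal $1$ on $[0,1]$ and interpolate linearly between the values $P(\lambda_k)=P_k$. Put $\Psi_p(r)=r^pP(r)$. Then
$$(R/r)^p\le\Psi_p(R)/\Psi_p(r)\le4(R/r)^{p+1}\quad\text{for }r\le R,$$
so $\Psi_p$ is a scale function. By (\ref{eq_Psi}), $\Psi^-(Q(x,r))\asymp\Psi_p(r)$.

Parts (a) and (d) of Lemma \ref{lem_box} give $\mathrm{FK}(\Psi_p)$ and $\mathrm{CS}(\Psi_p)$. These give the lower and the upper bound in $\mathrm{cap}(\Psi_p)$, respectively. If $p\in S$, part (b) and (\ref{eq_key}) give $\mathrm{PI}(\Psi_p)$. Conversely, assume $\mathrm{PI}(\Psi_p)$. Apply it on $B(x,\sqrt n\,r)$ to the function of part (e) for $Q(x,r)$. This gives $\Psi^+(Q(x,r))\lesssim\Psi_p(r)$, so $p\in S$ by (\ref{eq_key}).
\end{proof}

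From now on $\theta=1$, and balls refer to $g=4^{\widetilde N}g_0$. This metric is complete because $g\ge g_0$. It remains to compare its balls with the boxes $Q(x,r)$. Put
$$\kappa(x,r)=r\,2^{N^{>k(r)}(x)}.$$

\begin{lemma}\label{lem_balls}
Every ball has the form $B(x,\kappa(x,r))$. For each $\delta>0$, there is $C_\delta$ such that $B=B(x,\kappa(x,r))$ and $Q=Q(x,r)$ satisfy
$$C_\delta^{-1}B\subseteq\delta Q\subseteq C_\delta B,\qquad C_\delta^{-1}Q\subseteq\delta B\subseteq C_\delta Q$$
for all $x$ and $r$.
\end{lemma}

\begin{proof}
Write $k=k(r)$ and $\kappa=\kappa(x,r)$. We first prove that
\begin{equation}\label{eq_sandwich}
B(x,c\kappa)\subseteq Q(x,r)\subseteq B(x,C\kappa).
\end{equation}
For this purpose, we may measure lengths with the density $2^N$ in place of $2^{\widetilde N}$. By Lemma \ref{lem_cascade}, $\osc_QN^{>k}\le4n$. If $k=0$, this already gives (\ref{eq_sandwich}), so let $k\ge1$.

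Consider a curve from $x$, stopped when it first reaches $\partial Q$. For some $i$, its $i$-th coordinate sweeps an interval $J$ of length $\tau_i(r)\ge\ell_{i,k}$. The periodic function $2^{N_i^{\le k}}$ has mean $\lambda_k/\ell_{i,k}$. So the length of the curve is at least
$$2^{N^{>k}(x)-4n}\int_J2^{N_i^{\le k}}\dd t\gtrsim2^{N^{>k}(x)}\tau_i(r)\frac{\lambda_k}{\ell_{i,k}}=\kappa.$$
This proves the first inclusion.

For the second, let $\mathcal L_j=\prod_i\ell_{i,j}\Z$, and let $\pi_j(y)\in\mathcal L_j$ be the lower corner of the $j$-cell containing $y$. Each $N_i^{\le j}$ vanishes on $\ell_{i,j}\Z$. Hence, for $z\in\mathcal L_j$ and every $i$, the lattice edge from $z$ to $z+\ell_{i,j}e_i$ has length exactly $\lambda_j2^{N^{>j}(z)}$. The points $\pi_j(y)$ and $\pi_{j-1}(y)$ are joined by at most $nR_j$ edges of $\mathcal L_{j-1}$ inside one $j$-cell. Therefore
$$d(\pi_j(y),\pi_{j-1}(y))\lesssim\lambda_j2^{N^{>j}(y)}\le\lambda_j2^{n(k-j)}2^{N^{>k}(y)},\qquad1\le j\le k.$$
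The same bound with $j=0$ holds for $d(y,\pi_0(y))$. Since $\lambda_j\le4^{-n(k-j)}\lambda_k$, summation gives $d(y,\pi_k(y))\lesssim\lambda_k2^{N^{>k}(y)}\lesssim\kappa$ for $y\in Q$. Finally, $\pi_k(x)$ and $\pi_k(y)$ are joined by at most $2nr/\lambda_k$ edges of $\mathcal L_k$, through lower corners of $k$-cells meeting $Q$. Each such edge has length comparable to $\lambda_k2^{N^{>k}(x)}$. This proves (\ref{eq_sandwich}).

Now let $r\le R$ and $l=k(R)-k(r)$. The ratios $\kappa(x,R)/\kappa(x,r)$ and $\tau_i(R)/\tau_i(r)$ lie between $2^{-nl}R/r$ and $R/r$. Since $R/r\ge4^{n(l-1)}$, they lie between $2^{-n}(R/r)^{1/2}$ and $R/r$. The four asserted inclusions now follow from (\ref{eq_sandwich}) at the scales $Ar$ and $r/A$, with $A$ large in terms of $\delta$.

The function $\kappa(x,\cdot)$ is right-continuous and piecewise linear, jumps only downwards, and tends to $0$ at $0$ and to $\infty$ at $\infty$. So it takes every positive value.
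\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The implication (1)$\Rightarrow$(2) follows from Proposition \ref{prop_Fsigma} and Theorem \ref{thm_dual}. Assume (2), and take the metric $g$ constructed above. Let $B$ and $Q$ be paired as in Lemma \ref{lem_balls}, and write $k=k(r)$ and $\kappa=\kappa(x,r)$.

We have $B\subseteq CQ\subseteq C'B$, and boxes are contractible. So LC holds. The volume measure $2^{n\widetilde N}\dd x$ is comparable to a product of doubling measures. Hence $m(2B)\asymp m(Q)\asymp m(B)$, which is VD. By Lemma \ref{lem_cascade},
$$m(B)\asymp m(Q)\asymp\kappa^n\prod_{i=1}^n\prod_{j=1}^k\frac{Z(a_{i,j},n)}{Z(a_{i,j},1)}.$$
The double product lies between $1$ and $2^{n^2k}$, and $\kappa\ge\lambda_k$ when $k\ge1$. So (\ref{eq_h}) gives (\ref{eq_vol}).

Since $\widetilde N\ge0$ has bounded first and second derivatives, the formula for a conformal change of metric shows that $g$ has bounded curvature. Together with the lower bound on $V(x,1)$, this gives a positive injectivity radius \cite{CGT82}.

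If $p\in S$, then $\Theta(CQ)$ is uniformly bounded by (\ref{eq_key}). Since $B\subseteq CQ$ and $4CQ\subseteq C'B$, Proposition \ref{prop_box}(1) gives $\EHI_p$. Conversely, assume $\EHI_p$. Since $Q\subseteq CB$ and $2CB\subseteq C'Q$, Proposition \ref{prop_box}(2) shows that $\Theta(Q)$ is uniformly bounded. Thus $p\in S$ by (\ref{eq_key}), and $\mathcal H(\R^n,g)=S$.
\end{proof}

\end{document}
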